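\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[]{Blowup in finite and infinite time for supercritical wave maps without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study wave maps from $(1+d)$-dimensional Minkowski space, $d\geq3$, into an arbitrary closed Riemannian manifold, for large data and without symmetry. We prove that a solution with smooth, compactly supported data either scatters or has pointwise unbounded derivatives. In particular, every topologically nontrivial solution blows up in finite or infinite time. The second possibility does occur: in every odd dimension $d\geq5$ we construct a closed target and a topologically nontrivial wave map that is smooth for all times.
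\end{abstract}

\maketitle

\section{Introduction}

Let $(N,h)$ be a closed Riemannian manifold, isometrically embedded in $\R^n$ with second fundamental form $\mathrm{II}$. A \emph{wave map} is a solution $\phi:I\times\R^d\to N$ of
\begin{equation}\label{WM}
\Box\phi=\mathrm{II}(\phi)(\pd^\mu\phi,\pd_\mu\phi),\qquad \Box=-\pd_t^2+\Delta .
\end{equation}
The energy $E=\frac12\int|\pd\phi|_h^2\,dx$, where $\pd=(\pd_t,\nabla)$, is conserved. The rescaling $\phi(t/\lambda,x/\lambda)$ multiplies it by $\lambda^{d-2}$. We consider the supercritical range $d\geq3$, in which concentration costs no energy.

For the sphere, and for small perturbations of it \cite{DSW}, it is known that singularities form for open sets of data near a self-similar solution. Much less is known about which large data become singular. On the basis of co-rotational simulations for maps $\R^{1+3}\to\mathbb S^3$, Bizo\'n, Chmaj and Tabor \cite{BCT} conjectured that data of nonzero degree always do. In this paper we examine this principle with no assumption on the size or symmetry of the data and none on the geometry of the target.

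\subsection{The main results}

\begin{definition}
Smooth Cauchy data $(\phi_0,\phi_1)$ for Eq.~\eqref{WM} are \emph{admissible} if they equal $(p,0)$ outside a ball, for some $p\in N$. They are \emph{topologically nontrivial} if $\phi_0$ defines a nonzero element of $\pi_d(N,p)$.
\end{definition}

Admissible data have a unique maximal smooth solution on $[0,T_+)\times\R^d$, and $\pd\phi$ is unbounded if $T_+<\infty$, see \cite{SS}. The homotopy class is preserved. Throughout, we set
\[
k:=\lfloor d/2\rfloor+2,\qquad K:=30dk+1 .
\]

\begin{theorem}\label{Th:Dichotomy}
Let $d\geq3$, let $N$ be any closed Riemannian manifold, and let $\phi$ be the maximal solution with admissible data. Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] \emph{(Dispersion)} We have $T_+=\infty$ and $\|\phi(t)-p\|_{L^\infty}+\|\pd\phi(t)\|_{L^\infty}\lesssim\langle t\rangle^{-2/3}$. There is a free wave $u$ such that $\|\pd(\phi-u)(t)\|_{H^j}\to0$ as $t\to\infty$, for every $j$.
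\item[(ii)] \emph{(Blowup in finite or infinite time)} We have
\[
\limsup_{t\to T_+}\ \max_{1\leq|\alpha|\leq K}\|\pd^\alpha\phi(t)\|_{L^\infty}=\infty\qquad\text{and}\qquad\limsup_{t\to T_+}\|\pd\phi(t)\|_{H^k}=\infty .
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Th:Topology}
If the data in Theorem \ref{Th:Dichotomy} are topologically nontrivial, then \emph{(ii)} holds. Moreover, for every $A>0$ there is a $T_A=T_A(d,N,p)$ such that no topologically nontrivial solution with $E\leq A$ satisfies $|\pd^\alpha\phi|\leq A$, $1\leq|\alpha|\leq K$, on a time interval of length $T_A$.
\end{theorem}

This applies to all maps of nonzero degree into $\mathbb S^d$ with any smooth metric, and so to the perturbed spheres of \cite{DSW} with no smallness condition on the perturbation. It also applies to maps $\R^{1+3}\to\mathbb S^2$ with nonzero Hopf invariant.

One might expect that the blowup in Theorem \ref{Th:Topology} always takes place in finite time. Our third result shows that this is false.

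\begin{theorem}\label{Th:Global}
Let $d\geq5$ be odd. There exist $q\in\mathbb N$, a smooth metric on $N=\mathbb T^q\times\mathbb S^d$, and admissible, topologically nontrivial data for which $T_+=\infty$. The solution satisfies $\|\pd\phi(t)\|_{L^\infty}\gtrsim t^3$ for large $t$.
\end{theorem}

\begin{remark}(Pointwise bounds)
Finite energy and pointwise bounds on $K$ derivatives do not control the critical norm $\dot H^{d/2}\times\dot H^{d/2-1}$, since energy may sit at high frequencies on large sets. Thus alternative (ii) says more than the growth of a Sobolev norm: the solution loses regularity locally.
\end{remark}

\begin{remark}(What remains open)
The value of $K$ is not optimized, and we do not prove that $K=1$ suffices. The target in Theorem \ref{Th:Global} is built for the purpose. We do not decide whether infinite-time blowup can occur for the round sphere or for $d=3$.
\end{remark}

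\subsection{Large data for supercritical wave maps - Known results}

Self-similar blowup for the sphere goes back to Shatah \cite{Sha}, see also \cite{BB}. Rotationally symmetric targets are treated in \cite{STZ,CST}, and negatively curved examples are given in \cite{CST,DG,Wei}. Stability was proved in the co-rotational class, see \cite{Don,Glo} and the references there. It was extended to perturbed spheres by Donninger, Sch\"orkhuber and Wittenstein \cite{DSW} and to perturbations without symmetry by Donninger and Moscatelli \cite{DM}. These results concern special solutions and their neighborhoods.

The work closest to Theorem \ref{Th:Dichotomy} is that of Dodson and Lawrie \cite{DL}. They show that co-rotational maps from $\R^{1+3}$ into $\mathbb S^3$ or $\mathbb H^3$ scatter if their critical norm stays bounded. Their rigidity argument uses exterior energy estimates for radial waves, and their hypothesis forces the degree to vanish. For the harmonic map heat flow, Chen and Ding \cite{CD} deduced blowup from nontrivial topology by means of a monotonicity formula, for which no hyperbolic analogue is known. Infinite-time blowup of wave maps is known in the critical dimension $d=2$, see for instance \cite{HK}.

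\subsection{Outline of the proof}

\subsubsection{Reduction to a localized solution}
Suppose that a solution stays bounded but does not disperse. Limits of its translates have no incoming radiation. Among them we select one of minimal energy and show that its energy stays near a curve for all times. This follows the compactness and rigidity scheme of Kenig and Merle \cite{KM}. The use of the Duhamel formula from $t=-\infty$ is in the spirit of Tao \cite{Tao07}.

\subsubsection{Rigidity}
The main step is Theorem \ref{Th:Liouville}, by which such a solution is constant. For the energy-critical wave equation, the corresponding rigidity question is discussed in \cite{DKM}. We first compare the retarded and advanced representations of the solution, a variant of the double Duhamel argument, and deduce that the curve stays close to a timelike line. We then average in time with an invariant measure. This turns $\Box$ into a Helmholtz operator $\Delta+\mc D^2$ with $\mc D$ self-adjoint, and a Carleman estimate shows that the solution is static.

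The model for this last step is the absence of embedded eigenvalues \cite{Kato,KT}. The principle that solutions which do not radiate are stationary appears, for periodic spacetimes near infinity, in \cite{AS}, see also \cite{ASS}. Here we assume neither periodicity nor a rate of decay.

\subsubsection{A global solution}
The solution in Theorem \ref{Th:Global} is a shrinking lump that accelerates by emitting radiation, like a photon rocket \cite{Kin}. It collapses in finite proper time, but reaches the singularity only at $t=\infty$. We first construct its stress-energy tensor and then the metric on the target. This order of construction is due to Tao \cite{Tao16}, who used it to produce finite-time blowup for wave systems with a potential.

\subsection{Notation}
We write $m=\mathrm{diag}(-1,1,\dots,1)$, $2^*=\frac{2d}{d-2}$ and $W(\tau)=\sin(\tau|D|)/|D|$. The retarded and advanced fundamental solutions of $\Box$ are $\mc G_+$ and $\mc G_-$. For a function $u$ on spacetime, $L_su$ is the free wave with the same Cauchy data as $u$ at time $s$. We use the following standard facts about free waves $u$, see \cite{SS}.
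\begin{itemize}
\item $\|u(t)\|_{L^{2^*}}\to0$ as $|t|\to\infty$, uniformly for data in a compact subset of $\dot H^1\times L^2$.
\item $\|u\|_{L^{2(d+1)/(d-2)}(\R^{1+d})}\lesssim\|\pd u(0)\|_{L^2}$.
\item For $\tau\geq\frac12$ we have $|W(\tau)f|+|\pd W(\tau)f|\lesssim\tau^{-\frac{d-1}2}\|f\|_{W^{k,1}}$. If $d=3$, then also $|\pd^2W(\tau)f|\lesssim\tau^{-1}\|f\|_{W^{3,1}}$.
\end{itemize}

\section{Functional analytic setup}\label{Sec:Setup}

\subsection{Reformulation of the equation}
We put $p=0$ and extend $\mathrm{II}(p)$ to a symmetric bilinear map $B$ on $\R^n$. For a suitable cutoff $\zeta$ with small support, equal to $1$ near $0$, the map $\Psi(y)=y-\frac12\zeta(y)B(y,y)$ is a diffeomorphism. The embedding $\Psi|_N$ has vanishing Hessian at $p$. Writing $\phi$ for $\Psi\circ\phi$, we obtain
\begin{equation}\label{Eq}
\Box\phi=\mc N:=H(\phi)(\pd^\mu\phi,\pd_\mu\phi),\qquad H(0)=0,
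\end{equation}
where $H$ is smooth on $\R^n$ with values in the symmetric bilinear maps. The metric becomes a smooth matrix $h(y)$ with $h(0)=\mathrm{Id}$. The tensor
\[
T_{\mu\nu}=h(\pd_\mu\phi,\pd_\nu\phi)-\tfrac12m_{\mu\nu}h(\pd^\alpha\phi,\pd_\alpha\phi)
\]
is divergence free. This gives the conservation of $E=\int T^{00}$ and $P^i=\int T^{0i}$ and the local energy inequality. If $\bar\pd$ denotes the derivatives tangent to a backward light cone $C$, then the flux identity and the null structure give
\begin{equation}\label{Flux}
\int_C|\bar\pd\phi|^2\lesssim E,\qquad|\mc N|\lesssim|\phi|\,|\bar\pd\phi|\,|\pd\phi|\quad\text{on }C .
\end{equation}

\subsection{Bounded solutions}
Let $\kappa=\frac1{60}$ and
\[
\|f\|_X:=\|f\|_{L^2}+\sup_{x\in\R^d,\,R\geq1}R^{-\kappa}\|f\|_{H^k(B_R(x))} .
\]
Clearly $\|f\|_X\lesssim\|f\|_{H^k}$. Interpolating between $L^2(B_R)$ and $H^{K-1}(B_R)$, we also get
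\begin{equation}\label{Interp}
\|f\|_X\lesssim\|f\|_{L^2}+\|f\|_{W^{K-1,\infty}} .
\end{equation}

\begin{definition}
We denote by $\mc S_A(I)$ the set of $C^2$ wave maps on $I\times\R^d$ with $\phi(t)\in L^{2^*}$ and $\|\pd\phi(t)\|_X\leq A$ for all $t\in I$. We write $\rho:=|\phi|+|\pd\phi|$.
\end{definition}

In Sections \ref{Sec:Setup} and \ref{Sec:Reduction}, constants depend only on $d$, $N$, $p$ and $A$. Since $k>\frac d2+1$, Sobolev embedding and Eq.~\eqref{Eq} show that $\phi$, $\pd\phi$ and $\pd^2\phi$ are uniformly bounded and uniformly H\"older continuous. Hence, if the intervals $I_j$ exhaust $\R$, every sequence $\phi_j\in\mc S_A(I_j)$ has a subsequence that converges in $C^2_{\mathrm{loc}}$ to an element of $\mc S_A(\R)$. Limits of solutions are always understood in this sense.

On a unit cube $Q$, the Gagliardo--Nirenberg inequalities and $H(0)=0$ give
\begin{equation}\label{Moser}
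\|\mc N\|_{H^j(Q)}\lesssim_j\|\rho\|_{L^\infty(Q)}\|\pd\phi\|_{L^\infty(Q)}\|\pd\phi\|_{H^j(Q)} .
\end{equation}

\begin{lemma}\label{Le:Block}
Let $\phi\in\mc S_A(I)$, $(t,x)\in\R^{1+d}$ and $T\geq1$, and let $J\subset I\cap[t-2T,t-T]$ be an interval. Let $\chi(s,y)$ be a cutoff whose $y$-derivatives up to order $k$ are bounded by a fixed constant. Let $M(s)$ be the supremum of $\rho(s,\cdot)$ over the $\sqrt d$-neighborhood of $\supp\chi(s,\cdot)$. Then the free wave $u(t')=\int_JW(t'-s)(\chi\mc N)(s)\,ds$ satisfies
\begin{align}
|u(t,x)|+|\pd u(t,x)|&\lesssim T^{-2/9}\Big(T^{-1}\int_JM^2\Big)^{1/2},\label{Far}\\
|u(t,x)|+|\pd u(t,x)|&\lesssim T^\kappa\int_JM^2 .\label{Near}
\end{align}
The second bound also holds for $T=1$ and $J\subset I\cap[t-1,t]$.
\end{lemma}

\begin{proof}
By finite speed of propagation we may cut off $\chi\mc N$ to $B_{4T}(x)$ without changing $u$ within distance $\frac12$ of $(t,x)$. Call the result $F$. Summing \eqref{Moser} over cubes gives
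\[
\|F(s)\|_{H^k}\lesssim T^\kappa M(s)^2,\qquad\|F(s)\|_{W^{k,1}}\lesssim T^{2\kappa}M(s).
\]
The first bound, the energy estimate and Sobolev embedding imply \eqref{Near}. Put $\bar M=(T^{-1}\int_JM^2)^{1/2}$. For $d\geq4$ the dispersive estimate gives the bound $T^{-1/2+2\kappa}\bar M$, and \eqref{Far} follows.

Let $d=3$, so that $k=3$. Within distance $\frac12$ of $(t,x)$, the dispersive estimate gives $|\pd^2u|\lesssim T^{2\kappa}\bar M$. At a point of this ball, let $S_s$ be the section at time $s$ of its backward light cone. Kirchhoff's formula, \eqref{Flux} and the trace theorem give
\[
|u|\lesssim T^{-1}\int_JM(s)\int_{S_s}|\bar\pd\phi||\pd\phi|\,dS\,ds\lesssim T^{-1}\Big(\int_JM(s)^2\|\pd\phi(s)\|_{L^2(S_s)}^2\,ds\Big)^{1/2}\lesssim T^{-1/2+\kappa}\bar M .
\]
By interpolation, $|\pd u(t,x)|\lesssim T^{-1/4+3\kappa/2}\bar M\leq T^{-2/9}\bar M$.
\end{proof}

For bounded $\mu\geq0$ we have
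\begin{equation}\label{Super}
\mu^2+\sum_{T\in\{1,2,4,\dots\}}\min\{T^{-2/9}\mu,\,T^{1+\kappa}\mu^2\}\lesssim\mu^{11/10} .
\end{equation}
Hence an interval $[t-S,t]$ on which $M\leq\mu$ contributes $O(\mu^{11/10})$ to the Duhamel integral and its first derivatives at time $t$, uniformly in $S$.

\section{Reduction to a localized solution}\label{Sec:Reduction}

We call $\psi\in\mc S_A(\R)$ \emph{retarded} if $L_s\psi\to0$ in the sense of distributions as $s\to-\infty$. For any $\phi\in\mc S_A([s',s])$, Duhamel's formula and \eqref{Far} give
\begin{equation}\label{Tail}
|L_s\phi-L_{s'}\phi|+|\pd(L_s\phi-L_{s'}\phi)|\lesssim(t-s)^{-2/9}\qquad\text{for }t\geq s+1 .
\end{equation}
So if $\psi$ is retarded, then $L_s\psi\to0$ in $C^1_{\mathrm{loc}}$, and $\psi$ equals its Duhamel integral from $-\infty$.

\begin{lemma}\label{Le:Limits}
Let $\phi_j\in\mc S_A(I_j)$ converge to $\psi\in\mc S_A(\R)$. Suppose that all $\phi_j$ are retarded, or that $L_{s_j}\phi_j\to0$ in distributions for some $s_j\to-\infty$. Then $\psi$ is retarded.
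\end{lemma}

\begin{proof}
For fixed $s$, finite speed of propagation gives $L_s\phi_j\to L_s\psi$ in distributions. In both cases \eqref{Tail} implies that $|L_s\psi|\lesssim(t-s)^{-2/9}$ for $t>s+1$.
\end{proof}

\begin{lemma}\label{Le:Chain}
There are $\varepsilon_0,\Lambda>0$ such that every retarded $\psi\in\mc S_A(\R)$ has the following properties.
\begin{enumerate}
\item[(a)] If $\rho\leq\varepsilon_0$ on a half-space $\{t\leq t_0\}$, then $\psi=0$.
\item[(b)] If $\rho(t,x)\geq\varepsilon_0$, then $\rho(t',x')\geq\varepsilon_0$ at some point with $1\leq t-t'\leq\Lambda$ and $|x-x'|\leq\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Super}, the number $\mu=\sup_{t\leq t_0}\|\rho(t)\|_{L^\infty}$ satisfies $\mu\lesssim\mu^{11/10}$. For small $\varepsilon_0$ this forces $\mu=0$, and (a) follows from the conservation of energy. If (b) failed for every $\Lambda$, translation and Lemma \ref{Le:Limits} would give a retarded limit with $\rho(0,0)\geq\varepsilon_0$ and $\rho\leq\varepsilon_0$ for $t\leq-1$. This contradicts (a).
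\end{proof}

\begin{definition}
A solution $\psi$ on $\R^{1+d}$ is \emph{localized} if there is a function $x:\R\to\R^d$ such that
\[
\mc E(R):=\sup_{t\in\R}\int_{|y-x(t)|>R}T^{00}(t,y)\,dy\longrightarrow0\qquad\text{as }R\to\infty .
\]
\end{definition}

\begin{proposition}\label{Prop:Reduction}
If $\mc S_A(\R)$ contains a nonzero retarded solution, then it contains a nonzero localized solution.
\end{proposition}

\begin{proof}
Let $\mc C$ be the set of retarded $\psi\in\mc S_A(\R)$ that admit points $z_j=(t_j,x_j)$, $j\in\Z$, with
\[
z_0=0,\qquad1\leq t_{j+1}-t_j\leq\Lambda,\qquad|x_{j+1}-x_j|\leq\Lambda,\qquad\rho(z_j)\geq\varepsilon_0 .
\]
By Lemma \ref{Le:Chain}, a nonzero retarded solution has such a chain for $j\leq0$, after a translation. Recentering at $z_j$ and letting $j\to-\infty$ shows that $\mc C\neq\emptyset$. By Lemma \ref{Le:Limits} and a diagonal argument, $\mc C$ is compact. The energy is lower semicontinuous, so it attains its minimum on $\mc C$ at some $\psi\neq0$.

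Every limit of the translates $\psi(\cdot+z_j)$ belongs to $\mc C$, so its energy is at least that of $\psi$. No energy can therefore escape to infinity in such a limit, which means that
\[
\sup_j\int_{|y-x_j|>R}T^{00}(t_j,y)\,dy\to0\qquad\text{as }R\to\infty .
\]
The local energy inequality extends this to all times, with $x(t)=x_j$ on $[t_j,t_{j+1})$.
\end{proof}

\section{Localized solutions move along straight lines}\label{Sec:Line}

This section and the next prove the following Liouville theorem.

\begin{theorem}\label{Th:Liouville}
Let $d\geq3$. Every localized $\psi\in\mc S_A(\R)$ vanishes identically.
\end{theorem}

We assume that $E>0$ and allow constants to depend on $\psi$. The Cauchy data of $\psi$ form a precompact subset of $\dot H^1\times L^2$ modulo translations, because $\pd\psi$ is bounded in $C^1$ and $\mc E(R)\to0$. By the decay of free waves,
\begin{equation}\label{NoRad}
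L_s\psi\to0\quad\text{in distributions as }s\to\pm\infty .
\end{equation}

\subsection{The velocity}
The local energy inequality gives $|x(t)-x(s)|\leq|t-s|+C$. Put $v=P/E$. Then $|v|\leq1$, and equality would force $\psi(t)$ to be constant in the directions orthogonal to $v$. Thus $|v|<1$.

Let $\chi_R$ be a radial cutoff to $B_{2R}$ at scale $R$ that equals $1$ on $B_R$, and set
\[
Y_R(t)=\int\chi_R(y)\,y\,T^{00}(t,x(t)+y)\,dy,\qquad\text{so that}\qquad|Y_R(t)|\lesssim\int_0^{2R}\mc E .
\]
Given $t_0<t_1$, take $R=C(1+t_1-t_0)$ with $C$ so large that $|x(t)-x(t_0)|\leq R/4$ on $[t_0,t_1]$. For $a(y)=\chi_R(y-x(t_0))(y-x(t_0))$ we have
\[
\frac{d}{dt}\int a\,T^{00}=\int\pd_ia\,T^{0i}=P+O(\mc E(R/2)) .
\]
The function $a(y)-\chi_R(y-x(t_1))(y-x(t_1))-(x(t_1)-x(t_0))$ is $O(R)$ and vanishes on $B_{R/2}(x(t_1))$. Therefore
\begin{equation}\label{Center}
|x(t_1)-x(t_0)-v(t_1-t_0)|\lesssim R\,\mc E(R/2)+\sup_t|Y_R(t)|\lesssim\int_0^{2R}\mc E=o(R).
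\end{equation}
We replace $x(\cdot)$ by its piecewise linear interpolation at the multiples of a large constant. This changes it by a bounded amount and makes it Lipschitz with a constant $v_1<1$.

\subsection{Pointwise decay}

\begin{lemma}\label{Le:Pointwise}
We have $\rho(t,x)\lesssim\langle x-x(t)\rangle^{-7/10}$.
\end{lemma}

\begin{proof}
Let $\mf m(R)$ be the supremum of $\rho(t,x)$ over $|x-x(t)|\geq R$. Sobolev's inequality outside a ball and the $C^2$ bound show that $\mf m(R)\to0$. Suppose that $\mf m(R)\lesssim\langle R\rangle^{-\gamma}$ for some $0\leq\gamma<\frac12$. Fix $(t,x)$ with $R=|x-x(t)|$ large. By \eqref{NoRad}, $\psi$ is retarded. We estimate its Duhamel integral at $(t,x)$ in terms of $\tau=t-s$. Let $T_0\in[R/16,R/8)$ be a power of $2$.

For $\tau\leq T_0$ we may cut off the source to $B_{R/4+1}(x)$. Then $M\leq\mf m(R/2)$, and by \eqref{Super} this range contributes $O(\mf m(R/2)^{11/10})$.

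For $\tau\geq T_0$, let $\ell(\tau)=\big|\tau-|x-x(t-\tau)|\big|$ be the distance from $x(t-\tau)$ to the sphere $\pd B_\tau(x)$. The function inside the absolute value increases at a rate of at least $1-v_1$. So $\ell(\tau)\geq(1-v_1)|\tau-\tau_*|$ for some $\tau_*$. Let $\chi(t-\tau,\cdot)$ be a mollification at unit scale of the indicator function of $\{y:||y-x|-\tau|\leq\ell(\tau)/2+2\}$. Then $M(t-\tau)\lesssim\langle\tau-\tau_*\rangle^{-\gamma}$. By \eqref{Far}, the source $\chi\mc N$ contributes at most a constant times
\[
\sum_{T\geq T_0\text{ dyadic}}T^{-2/9-\gamma}\lesssim R^{-2/9-\gamma}.
\]

The source $(1-\chi)\mc N$ lies off the light cone, and contributes nothing if $d$ is odd. If $d$ is even, the kernel of $W(\tau)$ and its first derivatives are $O((\tau(\tau-|y|))^{-(d-1)/2})$ for $|y|\leq\tau-1$. As $\|\mc N(s)\|_{L^1}\lesssim E$, the contribution is bounded by
\[
\int_{T_0}^\infty\tau^{-3/2}\langle\tau-\tau_*\rangle^{-3/2}\,d\tau\lesssim R^{-3/2}.
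\]

Altogether, $\mf m(R)\leq\frac14\mf m(R/2)+CR^{-2/9-\gamma}$ for large $R$, whence $\mf m(R)\lesssim R^{-2/9-\gamma}$. We apply this successively with $\gamma=0,\frac29,\frac49,\frac{12}{25}$.
\end{proof}

\subsection{Decay of the energy}
We now pass to the Lorentz frame that moves with velocity $v$, and keep the notation. The curve is again a timelike graph. By \eqref{Center}, it satisfies $x(t)-x(s)=o(|t-s|)$ uniformly as $|t-s|\to\infty$. Lemma \ref{Le:Pointwise} persists, and $\pd\psi$, $\pd^2\psi$ remain bounded and uniformly continuous.

Let $z$ be a point of the curve. The part of the new time slice through $z$ at distance at least $R$ from $z$ lies in the domain of dependence of the exterior of $B_{cR}(z)$ in the old slice. So the energy in the new frame is finite, and $\psi$ is still localized. The proofs of \eqref{NoRad} and \eqref{Center} apply again, and now necessarily $v=0$. We make no further use of the norm $X$ in the proof of Theorem \ref{Th:Liouville}.

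The following linear estimate applies to waves with neither incoming nor outgoing radiation. We set
\[
\Gamma_R=\{(s,y):|y|\leq\tfrac1{10}(R+|s|)\},\qquad\|f\|_{*,R}=\sup\Big\{\Big|\int f\zeta\,dy\Big|:|\zeta|\leq1,\ |\nabla\zeta|\leq R^{-1}\Big\}.
\]

\begin{lemma}\label{Le:Linear}
Let $u\in C^2(\R^{1+d})$ and suppose that $L_su\to0$ in distributions as $s\to\pm\infty$. Write $\Box u=f+g$ with $f=1_{\Gamma_R}\Box u$. Then
\[
\|\pd u(0)\|_{L^2(\frac54R<|x|<\frac74R)}\lesssim R^{1-\frac d2}\int_\R\langle s\rangle^{-d}\|f(Rs)\|_{*,R}\,ds+\|g\|_{L^1_tL^2_x}.
\]
\end{lemma}

\begin{proof}
By scaling we take $R=1$. Denote the right-hand side by $\sigma$ and set
\[
\Sigma=\{|t|<1,\ 1<|x|<2\},\qquad\Sigma'=\{|t|<2,\ \tfrac12<|x|<3\},\qquad f_0=1_{|s|\leq10}f .
\]
By hypothesis, $u$ is given both by its retarded and by its advanced Duhamel integral. In either one, $g$ contributes $O(\sigma)$ to $\|\pd u\|_{L^2(\Sigma')}$, by the energy estimate. The same holds for $f-f_0$. Indeed, its support is separated from $\Sigma'$ by uniformly timelike vectors, on which $\pd\mc G_\pm$ and $\pd^2\mc G_\pm$ are $O(|s|^{-d})$. Thus $u_\pm=\mc G_\pm*f_0$ satisfy
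\[
\|\pd(u-u_+)\|_{L^2(\Sigma')}+\|\pd(u-u_-)\|_{L^2(\Sigma')}\lesssim\sigma .
\]

We claim that
\begin{equation}\label{ClosedGraph}
\|\pd u_+\|_{L^2(\Sigma)}\lesssim\|\pd(u_+-u_-)\|_{L^2(\Sigma')}+\|f_0\|_{(C^1)^*}.
\end{equation}
Consider the Banach space of distributions $f_0$ supported in $\Gamma_1\cap\{|s|\leq10\}$ for which the right-hand side is finite. On $\Sigma'$ we have $\Box u_\pm=0$. Take a null line with spatial direction $\omega$ through $(t,x)\in\Sigma'$. If $x\cdot\omega\geq0$, then along its future half $|y|\geq\max\{\frac12,|s|-2\}$, so this half misses $\Gamma_1$. If $x\cdot\omega\leq0$, the past half misses $\Gamma_1$.

By propagation of singularities \cite[Section 8.3]{Hor}, at every covector over $\Sigma'$ at least one of $u_+$ and $u_-$ is therefore microlocally smooth. Since $u_+-u_-\in H^1_{\mathrm{loc}}(\Sigma')$, we get $u_+\in H^1_{\mathrm{loc}}(\Sigma')$. The closed graph theorem gives \eqref{ClosedGraph}.

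Hence $\|\pd u\|_{L^2(\Sigma)}\lesssim\sigma$. The local energy inequality between the times $0$ and $t$, averaged over $|t|\leq\frac14$, completes the proof.
\end{proof}

\begin{proposition}\label{Prop:Line}
We have $\mc E(R)\lesssim\langle R\rangle^{2-d}$, and $x(\cdot)$ is bounded.
\end{proposition}

\begin{proof}
We translate so that $x(0)=0$. All estimates are uniform in the choice of the time origin. For large $R$ we have $|x(s)|\leq(R+|s|)/20$ for all $s$. Outside $\Gamma_R$, Lemma \ref{Le:Pointwise} then gives $|\mc N|\lesssim(R+|s|)^{-7/5}|\pd\psi|$, so that
\begin{equation}\label{Outer}
\|1_{\Gamma_R^c}\mc N\|_{L^1L^2}\lesssim R^{-2/5}\mc E(R/20)^{1/2}.
\end{equation}
We apply Lemma \ref{Le:Linear} to $\psi$, use $\|\mc N(s)\|_{L^1}\lesssim1$, and sum over shells. This yields
\[
\mc E(5R/4)\lesssim R^{2-d}+R^{-4/5}\mc E(R/20).
\]
Finitely many iterations give $\mc E(R)\lesssim\langle R\rangle^{2-d}$. If $d\geq4$, then $\mc E$ is integrable, and \eqref{Center} shows that $x(\cdot)$ is bounded.

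Let $d=3$. Then \eqref{Center} gives $|x(s)|\lesssim\log(2+|s|)$. Since $\int|y-x(s)|\,|\mc N(s,y)|\,dy\lesssim\sum_{j\geq0}2^{j}2^{-7j/10}2^{-j}<\infty$, it follows that
\[
\int|y|\,|\mc N(s,y)|\,dy\lesssim\log(2+|s|).
\]
We apply Lemma \ref{Le:Linear} to the odd part $u(t,x)=\psi(t,x)-\psi(t,-x)$. Its source is odd, so $\|f(s)\|_{*,R}\lesssim R^{-1}\log(2+|s|)$. Together with \eqref{Outer} this gives
\[
\|\pd u(0)\|_{L^2(|x|\simeq R)}\lesssim R^{-3/2}\log R+R^{-9/10}\lesssim R^{-9/10}.
\]
As $h(\psi)=\mathrm{Id}+O(|\psi|)$, we obtain, uniformly in $R$,
\[
|Y_R(0)|\leq\int|y|\,|T^{00}(0,y)-T^{00}(0,-y)|\,dy\lesssim1+\sum_{j\geq0}2^j\big(2^{-9j/10}2^{-j/2}+2^{-7j/10}2^{-j}\big)<\infty .
\]
The first inequality in \eqref{Center} now shows that $x(\cdot)$ is bounded.
\end{proof}

\section{Rigidity and proof of the dichotomy}\label{Sec:Rigidity}

\subsection{Unique continuation from infinity}
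Let $\mc D$ be a self-adjoint operator on a Hilbert space $\mf h$, and let $\Pi_0$ be the projection onto its kernel. For $V:\R^d\to\mf h$ and $r=|x|$ we write
\[
|\pd V|^2=|\nabla V|^2+|\mc DV|^2,\qquad J_a(V)=\int r^{2a}\big(|\pd V|^2+r^{-2}|V|^2\big)\,dx .
\]

\begin{lemma}\label{Le:Carleman}
Let $\delta=\frac1{20}$, $\beta\geq\frac1{10}$, $r_0>0$ and $\omega=\beta(\log r+(r_0/r)^\delta)$. Let $V\in C^2(\R^d;\mf h)$ vanish for $r\leq r_0$ and take values in the domain of $\mc D^2$, with $\mc D^2V$ continuous. If $J_0(V)+J_\beta(\Pi_0V)<\infty$, then
\[
\beta\int(r_0/r)^\delta e^{2\omega}\big(|\pd V|^2+r^{-2}|V|^2\big)\,dx\leq C(d)\int e^{2\omega}r^2|(\Delta+\mc D^2)V|^2\,dx .
\]
\end{lemma}

The proof is in Appendix \ref{AppA}. Note that weighted decay is assumed only for $\Pi_0V$. For the rest of $V$ it is part of the conclusion.

\begin{proof}[Proof of Theorem \ref{Th:Liouville}]
By Proposition \ref{Prop:Line} we may take $x(\cdot)=0$. Let $\Omega$ be the closure of the time translates of $\psi$ in $C^2_{\mathrm{loc}}$. It is compact. Each of its elements is a wave map with energy $E>0$ and with $\rho\lesssim\varrho:=\langle x\rangle^{-7/10}$. By the Krylov--Bogolyubov theorem, $\Omega$ carries a probability measure $\mu$ that is invariant under time translations. These act on $\mf h=L^2(\mu;\mathbb C^n)$ as a unitary group $e^{it\mc D}$.

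\emph{Step 1: A differential inequality.} Fix $b\in\R$. For $\psi\in\Omega$ let $w(t,x)=\psi(t+b,x)-\psi(t,x)$, and let $B[w]$ be the derivative of $H$ at $0$ in the direction $w$. Eq.~\eqref{Eq} gives
\begin{align*}
\Box w&=B[w](\pd^\nu\psi,\pd_\nu\psi)+O(\varrho^2|\pd w|+\varrho^3|w|),\\
\Box\big(B[w](\psi,\psi)\big)&=2B[w](\pd^\nu\psi,\pd_\nu\psi)+O(\varrho^2|\pd w|+\varrho^3|w|).
\end{align*}
Set $\tilde w=w-\frac12(1-\chi_R)B[w](\psi,\psi)$ with a large fixed $R$. Then $|w|\lesssim|\tilde w|$ and $|\pd w|\lesssim|\pd\tilde w|+\varrho^2|\tilde w|$, and the leading terms above cancel for $|x|\geq2R$.

Let $V(x)\in\mf h$ be the function $\psi\mapsto\tilde w(0,x)$. On it, $\pd_t$ acts as $i\mc D$, and $V$ has the regularity required in Lemma \ref{Le:Carleman}. We obtain
\begin{equation}\label{Ineq}
|(\Delta+\mc D^2)V|\lesssim\langle x\rangle^{-7/5}|\pd V|+\langle x\rangle^{-21/10}|V| .
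\end{equation}
Finite energy and Hardy's inequality give $J_0(V)<\infty$. The function $\psi\mapsto w(0,x)$ lies in the range of $e^{ib\mc D}-1$, so it is annihilated by $\Pi_0$. Therefore
\begin{equation}\label{Mean}
|\Pi_0V|+|\pd\Pi_0V|\lesssim\langle x\rangle^{-7/5}(|V|+|\pd V|).
\end{equation}

\emph{Step 2: Decay to all orders.} Suppose that $J_a(V)<\infty$ for some $a\geq0$, and put $\beta=a+\frac1{10}$. By \eqref{Ineq} and \eqref{Mean}, both $\int r^{2\beta+2}|(\Delta+\mc D^2)V|^2$ and $J_\beta(\Pi_0V)$ are finite. Lemma \ref{Le:Carleman}, applied to $(1-\chi_1)V$, gives $J_{a+3/40}(V)<\infty$. By induction, $J_a(V)<\infty$ for all $a\geq0$.

\emph{Step 3: Vanishing.} Fix $r_0>0$ and apply Lemma \ref{Le:Carleman} to $(1-\chi_{r_0})V$. Since $\delta<\frac15$, the terms in \eqref{Ineq} are absorbed by the left-hand side for large $\beta$. What remains is supported in $r_0\leq r\leq2r_0$, so that
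\[
\int_{r\geq3r_0}e^{2\omega}r^{-2-\delta}|V|^2\,dx\leq C(r_0)\,e^{2\omega(2r_0)} .
\]
We have $\omega(r)-\omega(2r_0)\geq\frac\beta2\log\frac32$ for $r\geq3r_0$. Letting $\beta\to\infty$ and then $r_0\to0$, we find $V=0$.

We use this for all rational $b$ and a countable dense set of points $x$. It follows that $\mu$-almost every $\psi\in\Omega$ is independent of time. For such a map $\pd_jT^{ij}=0$. Testing with $x_i\chi_R$ and letting $R\to\infty$ gives $0=\int\sum_iT^{ii}=(2-d)E$. This contradicts $E>0$.
\end{proof}

\subsection{Proof of Theorems \ref{Th:Dichotomy} and \ref{Th:Topology}}
By Proposition \ref{Prop:Reduction} and Theorem \ref{Th:Liouville}, every retarded solution in $\mc S_A(\R)$ is zero.

\begin{proof}[Proof of Theorem \ref{Th:Dichotomy}]
In case (i) all derivatives and all the norms $\|\pd\phi(t)\|_{H^j}$ are bounded, so the alternatives exclude each other. Suppose that (ii) fails. By \eqref{Interp} and the conservation of energy, $\phi\in\mc S_A([0,T_+))$ for some $A$. In particular $T_+=\infty$.

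Let $M(t)=\|\rho(t)\|_{L^\infty}$. If $t_j\to\infty$ and $x_j\in\R^d$, the translates of $L_0\phi$ by $(t_j,x_j)$ tend to zero in distributions. By Lemma \ref{Le:Limits}, every limit of the corresponding translates of $\phi$ is retarded, and hence zero. This proves that $M(t)\to0$.

In Duhamel's formula we now use \eqref{Super} for the dyadic blocks contained in $[t/2,t]$, and \eqref{Far} for the at most two remaining ones. For $t\geq4$ this gives
\[
M(t)\lesssim t^{-1}+\sup_{[t/2,t]}M^{11/10}+t^{-13/18}\|M\|_{L^2(0,t)} .
\]
Put $Z(t)=\sup_{s\leq t}\langle s\rangle^{2/3}M(s)$. Then $\|M\|_{L^2(0,t)}\lesssim Z(t)$, so that $\langle t\rangle^{2/3}M(t)\lesssim1+o(1)Z(t)$. Hence $Z$ is bounded and $M\in L^2(0,\infty)$.

By \eqref{Moser}, $\|\mc N\|_{H^j}\lesssim_jM^2\|\pd\phi\|_{H^j}$. Gr\"onwall's inequality shows that $\|\pd\phi\|_{H^j}$ is bounded and that $\mc N\in L^1_tH^j_x$, for every $j$. This implies scattering. Finally, $\|\pd(\Psi^{-1}(\phi)-\phi)\|_{H^j}\lesssim_jM\to0$, so (i) also holds in the original embedding.
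\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Topology}]
There is a $c>0$ such that $\|\phi(t)\|_{L^\infty}\geq c$ for every topologically nontrivial solution and all $t$. This excludes (i).

If no $T_A$ existed, then by \eqref{Interp} there would be an $A'$ and nontrivial solutions $\phi_j\in\mc S_{A'}([0,T_j])$ with $T_j\to\infty$. By the Strichartz estimate and the pigeonhole principle, there are intervals $I_j\subset[0,T_j]$ with $|I_j|\to\infty$ on which the $L^{2(d+1)/(d-2)}$ norm of $L_0\phi_j$ tends to zero. Let $t_j$ be the midpoint of $I_j$, and choose $x_j$ with $|\phi_j(t_j,x_j)|\geq c$. By Lemma \ref{Le:Limits}, the translates by $(t_j,x_j)$ have a nonzero retarded limit, which is impossible.
\end{proof}

\section{A global solution with nontrivial topology}\label{Sec:Global}

We now prove Theorem \ref{Th:Global}. This section is independent of the previous ones. Let $d\geq5$ be odd, so that the support of $\mc G_+$ is exactly the forward light cone.

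For a symmetric tensor $G$ put $T[G]=G-\frac12(\tr_mG)m$. This map is invertible, with inverse $T\mapsto T-\frac1{d-1}(\tr_mT)m$. If $\Phi$ is any smooth map into $(N,h)$, with tension field $\tau=\tr_m\nabla d\Phi$, then
\begin{equation}\label{Noether}
\dv T[\Phi^*h]=h(\tau,d\Phi).
\end{equation}
Wave maps are the maps with $\tau=0$.

\subsection{An accelerating lump}
Let $u=t-x_1$, $v=t+x_1$ and $x'=(x_2,\dots,x_d)$, so that $m=-du\,dv+|dx'|^2$. Consider the flow
\[
g_s(u,v,x')=(e^{-3s}u,\,e^sv,\,e^{-s}x'),\qquad X=-3u\pd_u+v\pd_v-x'\cdot\pd_{x'} .
\]
It combines a dilation with a boost, and $g_s^*m=e^{-2s}m$. We write $g=g_1$. Along the orbit $\gamma(s)=(-e^{-3s},e^s,0)$ we have $t\simeq e^s$ as $s\to\infty$. This orbit is surrounded by the invariant tubes
\[
\mc T_r=\{v>0,\ (uv^3+1)^2+v^2|x'|^2<r^2\},
\]
whose closures are compact modulo $g$. The fields $X$ and
\[
\Xi:=(d-3)X-\nabla_XX=-3d\,u\pd_u+(d-4)v\pd_v-(d-2)x'\cdot\pd_{x'}
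\]
are future timelike on $\gamma$, because $d\geq5$. We fix $r$ so small that this holds, and $u<0$, on $\overline{\mc T_{3r}}$.

Let $\chi\geq0$ be a smooth function on $\{v>0\}$, invariant under the flow and positive exactly on $\mc T_r$. With $|X|^2=-m(X,X)$, we define the invariant tensor $G_1$ by
\[
T[G_1]_{\mu\nu}=\chi|X|^{-4}X_\mu X_\nu .
\]
In a frame in which $X$ is at rest, $G_1=\frac{\chi|X|^{-2}}{d-1}\mathrm{diag}(d-2,1,\dots,1)\geq0$. From $X|X|^2=-2|X|^2$ and $\dv X=-(d+1)$ we obtain
\begin{equation}\label{Dust}
\dv T[G_1]=-\chi|X|^{-4}\,\Xi .
\end{equation}
Here and below, vectors and $1$-forms are identified by $m$. So the lump loses future timelike momentum, and radiation will carry this momentum away.

\subsection{Free waves that embed the tube}
Let $F\in C_c^\infty(\mc T_{2r})$ and $w=\mc G_+*F$. For $l\in\Z\cup\{\pm\infty\}$ we define on $\{v>0\}$
\[
w_l=\sum_{j\leq l}w\circ g^j .
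\]
On a compact set $Z\subset\{v>0\}$ only finitely many terms are nonzero. Indeed, for $j\ll0$ the set $g^jZ$ is outside the causal future of $\supp F$, as $v$ is too small there. For $j\gg0$ it lies in the timelike future of every point of $\supp F$, where $w$ vanishes.

The sum $w_\infty$ is invariant under $g$. The sum $w_0$ extends by zero to a smooth function on $\R^{1+d}$, has compact support at each time, and solves $\Box w_0=0$ outside $\mc T_{2r}$. It equals $w_\infty$ on $\mc T_{3r}\cap\{t\geq t_0\}$ for large $t_0$.

Let $D=\{1\leq v\leq e\}$. We have $|w(z)|\lesssim\langle z\rangle^{-1}$. For $z\in D$ and the indices $j$ that contribute, $|g^jz|\gtrsim\max\{e^j,e^{-3j}|z|\}$. Therefore
\begin{equation}\label{Infinity}
\sup_l|w_l(z)|\to0\qquad\text{as }z\to\infty\text{ in }D .
\end{equation}
Since $w_0\circ g^l=w_l$, the function $w_0$ is bounded.

\begin{lemma}\label{Le:Embed}
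There are $J\in\mathbb N$ and $F\in C_c^\infty(\mc T_r;\R^J)$ with the following properties. The map $w_\infty$ induces an embedding of $\overline{\mc T_{3r}}/g$, and the set $w_0(\R^{1+d}\setminus\mc T_{3r})$ has positive distance from $w_\infty(\overline{\mc T_{2r}})$.
\end{lemma}

\begin{proof}
Let $z\in\overline{\mc T_{3r}}$, and let $C(z)$ be its backward light cone. The point $\gamma(s)$ is in the timelike past of $z$ for $s\ll0$, but not for $s\gg0$. So $C(z)$ meets the open set $\mc T_r$.

Let $z'\in\{v>0\}$ lie outside the $g$-orbit of $z$. The cones $C(g^jz)$, $j\neq0$, and $C(g^jz')$, $j\in\Z$, form a locally finite family on $\mc T_r$. Each of them meets $C(z)$ in a nowhere dense set. Hence there is a point $y\in C(z)\cap\mc T_r$, $y\neq z$, that lies on none of them. We may also require a given vector $\xi\neq0$ to be transversal to $C(z)$ at $y$.

For sources supported near $y$, we have $w_\infty=w$ near $z$, and $w_l(z')=0$ for all $l$. The distributions $\mc G_+(z-\cdot)$ and $\xi^\mu\pd_\mu\mc G_+(z-\cdot)$ do not vanish near $y$. So there is a scalar source with
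\[
w_\infty(z)\neq0,\qquad\xi^\mu\pd_\mu w_\infty(z)\neq0,\qquad w_l(z')=0\quad\text{for all }l .
\]

We now collect finitely many such sources as the components of $F$. By compactness, finitely many make $w_\infty$ a nowhere vanishing immersion of $\overline{\mc T_{3r}}/g$. These already separate nearby points of the quotient. They also separate $w_\infty(\overline{\mc T_{2r}})$ from $0$ and, by \eqref{Infinity}, from $w_l(z')$ for large $z'\in D$.

The remaining triples $(z,z',l)$ that have to be separated form a compact set, with $l\in\Z\cup\{\pm\infty\}$. On it $z'$ is outside the orbit of $z$, and $w_\infty(z)-w_l(z')$ is continuous. Finitely many further components therefore separate these triples as well.
\end{proof}

Let $\Theta:\R^d\to\mathbb S^d$ be smooth, of degree one, and constant outside $B_{r/2}$. Set $\theta=\Theta(uv^3+1,vx')$ on $\mc T_r$, and extend it by that constant. With $w$ from Lemma \ref{Le:Embed}, let $G_2$ be the pullback under $(w_\infty,\theta)$ of the standard metric of $\R^J\times\mathbb S^d$. This tensor is invariant and positive definite on $\overline{\mc T_{3r}}$. The support of $\dv T[G_2]$ is compact in $\mc T_r$ modulo $g$. By \eqref{Dust}, we can fix $\varepsilon>0$ so small that
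\begin{equation}\label{Loss}
\dv T[G_1+\varepsilon G_2]=-\chi\,\widetilde\Xi
\end{equation}
with $\widetilde\Xi$ smooth and future timelike on $\overline{\mc T_r}$.

\subsection{The radiation}
For a $1$-form $\mf f$ put $\mf g\mf f=e^{-2}g^*\mf f$. Then $\dv(g^*S)=\mf g\dv S$ for symmetric tensors $S$. If $\mf f$ has compact support in $\{v>0\}$, we set $\mc P\mf f=\sum_{j\in\Z}\mf g^j\mf f$.

Locally, a future timelike field is a combination of constant future null vectors with smooth positive coefficients. A partition of unity thus gives a finite sum
\begin{equation}\label{Null}
\chi\,\widetilde\Xi=\mc P\sum_i\sigma_i\,\xi_i ,
\end{equation}
where the $\xi_i$ are constant future null vectors, and the functions $\sigma_i\geq0$ are smooth with compact support in $\overline{\mc T_r}$.

Fix one term $\sigma\xi$ and choose linear coordinates $(s,y)$ with $\xi=\pd_s$. Consider amplitudes $a=\alpha(s)\beta(y)$, where $\beta\in C_c^\infty$ and $\alpha$ increases smoothly from $0$ to $1$ over a compact interval. Then $\pd_s(a^2)$ is a nonnegative bump function, and we may use it as a mollifier. We mollify $\sigma$ and replace the convolution by a Riemann sum. This approximates $\sigma$ in $C^1$ by finite sums of functions $\pd_s(a^2)$, in which the supports of $\pd_sa$ are arbitrarily small and close to $\supp\sigma$.

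For each such amplitude define the complex-valued wave
\[
b=\mc G_+*\big(2i\,\pd_sa\;e^{i\lambda\xi_\mu x^\mu}\big).
\]
We solve $2i\pd_sa_j=-\Box a_{j-1}$ with $a_0=a$ and $a_j=0$ in the far past. The energy estimate and Sobolev embedding then give the geometric optics expansion $b\sim\lambda^{-1}e^{i\lambda\xi_\mu x^\mu}\sum_j\lambda^{-j}a_j$ in $C^2_{\mathrm{loc}}$. Consequently, as $\lambda\to\infty$,
\[
\mathrm{Re}(\Box b\;d\bar b)=\pd_s(a^2)\,\xi+O(\lambda^{-1})\qquad\text{in }C^1 .
\]

Let $Q=\supp\pd_sa$. The orbits of $X$ are timelike and $Q$ is small, so for $j\geq1$ the set $g^jQ$ lies in the timelike future of every point of $Q$. Hence $b\circ g^j$ vanishes near $Q$ for all $j\neq0$. The invariant sum $b_\infty$ therefore satisfies
\[
\mathrm{Re}(\Box b_\infty\,d\bar b_\infty)=\mc P\,\mathrm{Re}(\Box b\;d\bar b).
\]

We take all these waves as separate components of a map $b$ into $\mathbb C^{J'}$ and set
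\[
\Phi_\infty=(w_\infty,\theta,b_\infty),\qquad\Phi=(w_0,\theta,b_0).
\]
We equip $\R^J\times\mathbb S^d\times\mathbb C^{J'}$ with the product metric $h_0$ in which the first two factors are multiplied by $\varepsilon$. Let $G_0=\Phi_\infty^*h_0\geq\varepsilon G_2$. By \eqref{Noether}, \eqref{Loss} and \eqref{Null},
\[
\dv T[G_0+G_1]=\mc P\mf e .
\]
Here $\mf e$ is smooth, has support in a fixed compact subset of $\mc T_{2r}$, and can be made arbitrarily small in $C^1$ while $\varepsilon$ and $G_2$ stay fixed.

To remove this error, we consider the \emph{moments} $Z\mapsto\int\mf f(Z)$ of a $1$-form $\mf f$, where $Z$ ranges over the Killing fields of $m$. We have
\[
\int(\mf g\mf f)(Z)=e^{d-1}\int\mf f(g_*Z).
\]
The eigenvalues of $g_*$ on Killing fields are $e^{-3}$, $e^{\pm2}$, $e^{\pm1}$ and $1$. Since $d\geq5$, the map $1-\mf g$ is invertible on moments.

We can thus choose $\mf b$ in a fixed finite-dimensional space of test forms on $\mc T_{2r}$, depending linearly on the moments of $\mf e$, such that $\mf e-\mf b+\mf g\mf b$ has vanishing moments. By Lemma \ref{Le:Div} it equals $\dv S_0$, where $S_0$ is symmetric, has support in a fixed compact subset of $\mc T_{2r}$, and satisfies $\|S_0\|_{C^0}\lesssim\|\mf e\|_{C^1}$. The invariant tensor $S=\sum_j(g^j)^*S_0$ has $\dv S=\mc P\mf e$. Define $G$ by $T[G]=T[G_0+G_1]-S$. For sufficiently small $\mf e$ we obtain
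\begin{equation}\label{Conserved}
G>0\qquad\text{and}\qquad\dv T[G]=0\qquad\text{on }\mc T_{3r}.
\end{equation}
Moreover, there is a compact set $\mc K\subset\mc T_{2r}/g$ outside which $G=G_0$ and $\Phi_\infty$ is a wave map for $h_0$.

\subsection{The target metric}

\begin{proof}[Proof of Theorem \ref{Th:Global}]
By Lemma \ref{Le:Embed}, $\Phi_\infty$ identifies $\mc T_{3r}/g$ with an embedded submanifold $\Sigma$. Let $\pi$ be the normal projection onto $\Sigma$ near $\mc K$, and put
\[
h_1=h_0+\pi^*(G-G_0).
\]
Along $\Sigma$, this form equals $G$ on tangent vectors and $h_0$ on normal vectors, and the two subspaces remain orthogonal. So $h_1$ is a metric near $\Sigma$. By \eqref{Noether} and \eqref{Conserved}, the tension field $\tau_1$ of $\Phi_\infty$ for $h_1$ is normal to $\Sigma$. It vanishes outside $\mc K$.

Both $|X|^2\tau_1$ and $|X|^{-2}m$ are invariant under $g$, and hence defined on $\Sigma$. We set
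\[
f(y)=\tfrac2{d+1}\,h_0\big((|X|^2\tau_1)(\pi y),\exp_{\pi y}^{-1}y\big),\qquad h_2=h_1+f\,\pi^*(|X|^{-2}m).
\]
Since $f=0$ on $\Sigma$, the form $h_2$ is also a metric near $\Sigma$. The formula for the Christoffel symbols shows that the tension field for $h_2$ is
\[
\tau_2=\tau_1-\tfrac12\tr_m(|X|^{-2}m)\,\mathrm{grad}f=0 .
\]
Let $h=h_0+\vartheta(h_2-h_0)$, where $0\leq\vartheta\leq1$ is a cutoff in the distance to $\Sigma$ that equals $1$ near $\Sigma$. If its support is thin enough, $h$ is a smooth metric that equals $h_0$ outside an arbitrarily small neighborhood of $\mc K$.

Now take $t_0$ large. On $\mc T_{3r}\cap\{t\geq t_0\}$ we have $\Phi=\Phi_\infty$, which is a wave map for $h$. Outside $\mc T_{3r}$, the map $\Phi$ consists of free waves and a constant. By Lemma \ref{Le:Embed}, its values there avoid the region in which $h\neq h_0$. So $\Phi$ is a smooth wave map on $[t_0,\infty)\times\R^d$, and its data at $t_0$ are admissible. Its range is bounded, so we may replace the flat factors by a large torus.

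Each orbit of $X$ in $\mc T_r$ crosses each time slice exactly once. Thus $\theta(t,\cdot)$ has degree $\pm1$, and the data are topologically nontrivial. Finally, $\Phi_\infty$ is an immersion with $\Phi_\infty\circ g=\Phi_\infty$. Hence $|\pd_u\Phi(\gamma(s))|\simeq e^{3s}\simeq t^3$ as $s\to\infty$. A translation in time completes the proof.
\end{proof}

\appendix

\section{Proof of Lemma \ref{Le:Carleman}}\label{AppA}

We use the classical commutator method with a convex weight, compare \cite{KT}. Suppose first that $\mc D$ is bounded and that $V$ has compact support. Put
\[
s=\log r,\qquad\Lambda^2=-\Delta_{\mathbb S^{d-1}}+\big(\tfrac{d-2}2\big)^2,\qquad Z=e^\omega r^{\frac{d-2}2}V .
\]
Primes denote $s$-derivatives. For $r\geq r_0$ we have $\beta/2\leq\omega'\leq\beta$, $\omega''=\beta\delta^2(r_0/r)^\delta$ and $\omega''''=\delta^2\omega''$. The integral on the right-hand side of the claim equals $\|SZ+AZ\|^2$ in $L^2(\R\times\mathbb S^{d-1};\mf h)$, where
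\[
S=\pd_s^2+\omega'^2-\Lambda^2+e^{2s}\mc D^2,\qquad A=-2\omega'\pd_s-\omega'' .
\]
Integration by parts gives
\[
2\,\mathrm{Re}\langle SZ,AZ\rangle=\int4\omega''|Z'|^2+(4\omega'^2-\delta^2)\omega''|Z|^2+4\omega'e^{2s}|\mc DZ|^2 ,
\]
and $4\omega'^2-\delta^2\geq3\omega'^2$. Pairing $SZ$ with $\omega''Z$ gives
\[
\int\omega''|\Lambda Z|^2\leq\|SZ\|\,\|\omega''Z\|+\int\omega''\big((\omega'^2+\delta^2)|Z|^2+e^{2s}|\mc DZ|^2\big).
\]
Together these yield
\[
\int\omega''\big(|Z'|^2+\beta^2|Z|^2+|\Lambda Z|^2+e^{2s}|\mc DZ|^2\big)\lesssim\|SZ+AZ\|^2,
\]
which implies the claim. By cutting off at infinity, the claim extends to all $V$ with $J_\beta(V)<\infty$, still for bounded $\mc D$.

In the general case we may assume that the right-hand side is finite. Let $V_j$ be the projection of $V$ onto the spectral set $\{j^{-1}\leq|\mc D|\leq j\}$ and onto the spherical harmonics of degree at most $j$. These projections commute with $\Delta+\mc D^2$. The function $U=r^{(d-1)/2}V_j$, with values in $L^2(\mathbb S^{d-1};\mf h)$, solves
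\[
\pd_r^2U+\mc D^2U=F+O_j(r^{-2}|U|),\qquad r^{\beta+1}F\in L^2(dr).
\]
So $\eta=(|\pd_rU|^2+|\mc DU|^2)^{1/2}$ satisfies $|\pd_r\eta|\leq|F|+C_jr^{-2}\eta$. It is square integrable because $J_0(V)<\infty$. Gr\"onwall's inequality from infinity gives $\eta(r)\lesssim_j\int_r^\infty|F|$ for $r\geq1$, and Hardy's inequality gives $r^\beta\eta\in L^2(dr)$.

Thus $J_\beta(V_j)<\infty$, and the estimate holds for $\Pi_0V+V_j$ with a constant independent of $j$. We let $j\to\infty$ and apply Fatou's lemma. \qed

\section{The symmetric divergence equation}\label{AppB}

\begin{lemma}\label{Le:Div}
Let $\mc O\subset\R^{1+d}$ be open and connected, and let $\mc O_0\subset\mc O$ be compact. Suppose that $\mf f$ is a smooth $1$-form supported in $\mc O_0$ with $\int\mf f(Z)=0$ for all Killing fields $Z$ of $m$. Then $\mf f=\dv S$ for a smooth symmetric tensor $S$ with $\|S\|_{C^0}\lesssim\|\mf f\|_{C^1}$. Its support lies in a compact subset of $\mc O$ that depends only on $\mc O_0$.
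\end{lemma}

\begin{proof}
By the Poincar\'e lemma with compact supports, a test function on $\mc O$ with integral zero is the divergence of a compactly supported vector field. The field can be chosen with controlled support and without loss in the $C^1$ norm.

The translation moments vanish, so $\mf f^\nu=\pd_\mu B^{\mu\nu}$. The Lorentz moments vanish, so $\frac12(B^{\mu\nu}-B^{\nu\mu})$ has integral zero. It therefore equals $\pd_\lambda C^{\lambda\mu\nu}$ with $C^{\lambda\mu\nu}=-C^{\lambda\nu\mu}$. Belinfante's symmetrization
\[
S^{\mu\nu}=B^{\mu\nu}+\pd_\lambda\big(-C^{\lambda\mu\nu}+C^{\mu\lambda\nu}+C^{\nu\lambda\mu}\big)
\]
is symmetric. The bracket is antisymmetric in $\lambda$ and $\mu$, so $\pd_\mu S^{\mu\nu}=\mf f^\nu$.
\end{proof}

\end{document}
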